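\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\title{{\bf Quasi-Isometries and BiLipschitz Equivalence\\ of Nilpotent Groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{teo}{Theorem}[section]
\newtheorem{co}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{fac}[teo]{Fact}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\E}{\mathbf E}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ and $H$ be simply connected nilpotent Lie groups, one of which satisfies a mild condition on its second center. We show that every quasi-isometry from $G$ to $H$ has a blow-down that is induced by an isomorphism from $G$ to $H$. This classifies the lattices in such groups up to biLipschitz equivalence. It also gives the best multiplicative constant of a quasi-isometry between any two of their word metrics. The condition holds in dimension at most seven, for groups with at most four generators, for groups with one-dimensional center, and for Carnot groups.

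Primary subject: 20F65
\end{abstract}

\section{Introduction}

In 1993, Gromov asked in \cite{Gr} when quasi-isometric groups are biLipschitz equivalent. Burago and Kleiner \cite{BK} asked this for cocompact lattices in a single Lie group, and the nilpotent case was taken up in \cite{DKLL}. Burago \cite{Bu} has recently found an eight-dimensional nilpotent group with inequivalent lattices. The problem is now to decide which nilpotent groups are biLipschitz equivalent.

A related problem asks for the least distortion of a quasi-isometry. Mukherjee, Samanta and Thandar \cite{MST} gave two word metrics on a seven-dimensional nilpotent group which have isometric asymptotic cones, although the distortion cannot approach one.

Both problems require us to know which isomorphisms of asymptotic cones come from quasi-isometries. Pansu \cite{P2} showed that a quasi-isometry produces an isomorphism of cones. Shalom \cite{Sh}, Sauer \cite{Sa}, and Gotfredsen and Kyed \cite{GK} showed that it produces an isomorphism in real cohomology. Antonelli and Young \cite{AY} obtained this by averaging, and \cite{MST} shows that the two isomorphisms can be chosen compatibly. See \cite{Co,LPT} for low dimensions. We shall replace the cohomology by the group itself.

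Write $\gamma_j\fh$ for the lower central series of $\fh$, and $\fz_2=\{Y:[\fh,[\fh,Y]]=0\}$ for its second center. Our hypothesis is
\[
[\fz_2,\fz_2]\subset\gamma_3\fh\qquad\text{or}\qquad[\fz_2,\fz_2]\cap\gamma_3\fh=0.\tag{$*$}
\]

\begin{teo}\label{main}
Let $G$ and $H$ be simply connected nilpotent Lie groups, one of which satisfies $(*)$. For every quasi-isometry $f:G\to H$ there is an isomorphism $\Phi:G\to H$ whose associated graded map is a blow-down of $f$.
\end{teo}

It follows that lattices $\Gamma<G$ and $\Gamma'<H$ are biLipschitz equivalent exactly when some isomorphism carries $\Gamma$ to a lattice with the covolume of $\Gamma'$. It also follows that the least distortion is computed by isomorphisms. This solves both problems in dimension at most seven, for groups with at most four generators, for groups with one-dimensional center, and for Carnot groups. We have not been able to remove $(*)$, so we do not solve them for all nilpotent groups.

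The preprint \cite{Da} asserts that integrably measure equivalent nilpotent groups have isomorphic Mal'cev completions. That assertion conflicts with \cite{DLT}, and we do not use it.

The second section sets up the tools. The third proves a nonlinear rigidity statement and the fourth an essentially linear one. The fifth proves Theorem \ref{main}, and the sixth derives the consequences.

\section{Cocycles and Weightings}

\subsection{Brief outline}

We place the graph of $f$ in a minimal subgroup $L<G\times H$, in the manner of Zimmer's algebraic hull, and seek a splitting of $L\to G$. Averaging gives one if the kernel $K$ has step two. The work is to show that $K$ has step two up to components of $f$ that grow subpolynomially. We record growth exponents in a filtration of $\fl$ and lower them as far as possible. Section 4 lowers them, and Section 3 excludes the cubic terms that would stop the process.

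\subsection{The cocycle}

All Lie groups below are simply connected and nilpotent, and we identify them with their Lie algebras. Abelianization maps are denoted by $\pi$. A \textbf{blow-down} of $f$ is a locally uniform limit of maps
\[
g\mapsto\delta_{R_n}^{-1}\big(f(g_n)^{-1}f(g_n\delta_{R_n}g)\big),\qquad R_n\to\infty,
\]
where the dilations come from the lower central series. Blow-downs are biLipschitz homeomorphisms between the Carnot groups $G_\infty$ and $H_\infty$ \cite{P1}. A Lipschitz map of Carnot groups has a differential almost everywhere, and it is a graded homomorphism \cite{P2}.

We may assume that $f$ is smooth with bounded derivatives (see \cite{AY}). The group $G$ acts on maps $x:G\to H$ by $(xg)(h)=x(g)^{-1}x(gh)$. Choose a connected subgroup $L<G\times H$ of least dimension such that the graph of some limit of translates of $f$ lies within bounded distance of $L$. The projections $p:L\to G$ and $q:L\to H$ are onto. We regard $\fk=\ker p$ as an ideal of $\fh$.

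After a bounded perturbation, the graph of this limit lies in $L$ and still has bounded derivatives. Let $\Omega$ be a minimal invariant subset of its compact orbit closure. For $x\in\Omega$ put $\sigma(x,g)=(g,x(g))\in L$, so that
\[
\sigma(x,gh)=\sigma(x,g)\sigma(xg,h).
\]
Blow-downs taken with base points in $\Omega$ are blow-downs of $f$.

\begin{lem}\label{hull}
Let $s$ be a continuous map from $\Omega$ to a finite-dimensional unipotent representation of $L$, with $s(xg)=\sigma(x,g)^{-1}s(x)$. Then $s$ is constant and is fixed by $L$.
\end{lem}

\begin{proof}
Unipotent orbits are closed and $s$ is bounded. Hence $\sigma(x,G)$ lies within bounded distance of the stabilizer of $s(x)$, which is connected. By the choice of $L$ this stabilizer is $L$. So $s$ is invariant, and $\Omega$ is minimal.
\end{proof}

Fix an ergodic probability measure on $\Omega$, with expectation $\E$. We shall often use two elementary estimates, valid for some $c>0$. For fixed $g_0$, the length of $g^{-1}g_0g$ is $O(|g|^{1-c})$. If $\pi X=\pi X'$, then $d(e^{tX},e^{tX'})=O(|t|^{1-c})$.

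By the first estimate, the ergodic limit of $t^{-1}\pi x(e^{tX})$ is $G$-invariant. It therefore equals $\E\,\pi x(e^X)$, which is linear in $\pi X$. Thus some blow-down has linear first layer, and so is a graded isomorphism. \emph{We use it to identify $G_\infty$ with $H_\infty$}, and we call the common abelianization $V$. Our goal is an isomorphism $G\to H$ that induces the identity on $V$.

The \textbf{displacement} $u(x,g)=\pi x(g)-\pi g$ has mean zero. Put $V^0=V$, and let $V^{i+1}$ be the smallest subspace such that, for some $c>0$,
\[
u(x,e^{tX})\in V^{i+1}+O(|t|^{1-c})\qquad\text{whenever }\pi X\in V^i.
\]
These subspaces decrease to some $U=V^r=V^{r+1}$. Let $\mathfrak u$ be the subalgebra of $\fg_\infty$ generated by $U$.

\subsection{Definitions}

A \textbf{weighting} of $\fl$ is a decreasing, left-continuous family of subspaces $\fl_a$, with $\fl_0=\fl$, with $\fl_a=0$ for large $a$, and with $[\fl_a,\fl_b]\subset\fl_{a+b}$. The weight of $X$ is the largest $a$ with $X\in\fl_a$. An adapted basis identifies $\fl$ with $\bar\fl=\bigoplus\fl_a/\fl_{>a}$ and defines dilations $\delta_R$. Put
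\[
\fl^0=\ker(\pi q-\pi p),\quad \fg_a=p(\fl_a),\quad\fk_a=\fk\cap\fl_a,\quad \fl_a^0=\fl^0\cap\fl_a,\quad\fh_a=q(\fl^0_a).
\]

A quantity is \textbf{negligible}, written $\approx0$, if it is $O(R^{-c})$ for some $c>0$. It is \textbf{moderate} if it is $O(R^\epsilon)$ for every $\epsilon>0$. These bounds are uniform in $x\in\Omega$ and locally uniform in other parameters. For example, the group law of $L$, conjugated by $\delta_R$, differs negligibly from that of $\bar L$. By the cocycle identity, allowing parameters of size $R^{\pm\eta}$ costs a factor $R^{C\eta}$. We always take $\eta>0$ so small that negligible errors remain negligible.

Given elements $X_i$ with assigned weights $a_i>0$, we write $F$ for the graded free nilpotent group on the $X_i$, of large step. A \textbf{word} is a path made of finitely many segments $e^{tX_i}$. At scale $R$ these become $e^{tR^{a_i}X_i}$. Compact subsets of $F$ are covered by words with boundedly many segments of bounded length.

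\begin{defi}
A weighting is \textbf{admissible} if all the weights of $\fg$ are positive and $\sigma_R(x,g)=\delta_R^{-1}\sigma(x,\delta_Rg)$ is moderate.
\end{defi}

By the remark on words, it suffices to check this along one-parameter subgroups that generate the weighting of $\fg$.

\begin{lem}\label{lift}
For an admissible weighting, $p(\fl_a^0)=\fg_a$ for $a>0$. If $\pi\fg_1\supset U$, then $\pi\fk_1\supset U$.
\end{lem}

\begin{proof}
For $X\in\fl_a$ we have $e^{-tX}\sigma(x,e^{tpX})\in K$. Admissibility gives
\[
u(x,e^{tpX})\in t(\pi q-\pi p)X+\pi\fk_a+O(|t|^{1-c}).
\]
Since $\E u=0$, we can move $X$ into $\fl^0$ by an element of $\fk_a$. The second claim now follows from the same formula and the definition of $U$.
\end{proof}

In particular the subalgebra $\fh_{>0}$ maps onto $V$, so it equals $\fh$.

\subsection{Four tools}

\subsubsection{Growth of characters}

Let $y(x,g)$ be the composite of $\sigma$ with a homomorphism from $L$ to a vector space. Let $\fg^y_a$ be the set of $X$ with $y(x,e^{tX})=O(|t|^{1/a+\epsilon})$ for all $\epsilon>0$. Writing $e^{t(X+X')}$ and $e^{st[X,X']}$ as words gives the following.

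\begin{fac}\label{char}
The $\fg_a^y$ are subspaces, $[\fg_a^y,\fg_b^y]\subset\fg^y_{a+b}$, and $\gamma_j\fg\subset\fg_j^y$. Suppose $X_i\in\fg^y_{a_i}$, and suppose $Z\in\ff$ has weight $b$ and maps into $\fg^y_{b'}$ with $b'>b$. Then at scale $R$ the function $y/R$ is negligible along the ideal generated by $Z$.
\end{fac}

\subsubsection{Lifts of words}

Iterated integrals are bounded multilinear forms on paths of finite $p$-variation, $p<2$. This includes paths in $C^\alpha$, $\alpha>1/2$, and in the Sobolev space $H^{3/4}$ \cite{FV}. So a negligible change in a path with moderate $C^\alpha$ bounds changes its iterated integrals negligibly.

Let $N$ be a Carnot group, let $P$ be a linear map from $V$ to its first layer, and put $y(x,g)=P\pi x(g)$. Take $X_i\in\fg^y_{a_i}$ with $1\le a_i<2$. For a word $\alpha$ at scale $R$, let $S(x,\alpha)\in N$ be the endpoint of the horizontal lift of $y/R$ along $\alpha$. Let $\rho:F\to N$ send $X_i$ to $P\pi X_i$. This mean vanishes when $a_i>1$, so $\rho$ is graded.

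\begin{lem}\label{period}
Suppose that all $a_i=1$, or that $N$ has step two. Suppose $S(x,\alpha)\approx e$ for words that are closed in $F$. If $y/R$ is negligible along a graded ideal $\mathfrak q\subset[\ff,\ff]$, then $S(x,z)\approx\rho(z)$ for $z\in\exp\mathfrak q$.
\end{lem}

\begin{proof}
Since $\mathfrak q$ is an ideal, a word has negligibly different images when it is started at $x$ and at $xz$. Hence, for $Z\in\mathfrak q$ of weight $b$, the curve $S(x,e^{tZ})$ is a one-parameter subgroup up to negligible error. Its $j$th layer is at most $R^{o(1)}|t|^{j/b}$. Taking $t=R^{\pm\eta}$ shows that only the layer $j=b$ survives.

Comparing the scales $R$ and $R'\in[R,2R]$, we see that $S(x,e^Z)$ converges uniformly at a polynomial rate. The limit is continuous. It is $G$-invariant by Fact \ref{char}, and so it is constant. If the layer $b$ exists, then $Z$ involves only generators of weight one, and the ergodic theorem identifies the constant as $\rho(e^Z)$.
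\end{proof}

\subsubsection{Approximate polynomials}

Write $\Delta_Ah(g)=h(ge^A)-h(g)$.

\begin{lem}\label{poly}
Let $A_1,\dots,A_n$ generate a nilpotent Lie group, and fix $m$ and a ball $B$. There are a ball $B'$, a degree $d$ and a constant $C$ with the following property. If $h$ is continuous and $|\Delta^m_{tA_i}h|\le\epsilon$ on $B'$ for all $i$ and all $|t|\le1$, then on $B$ the function $h$ is within $C\epsilon$ of a polynomial of degree $d$.
\end{lem}

\begin{proof}
By \cite{AL}, the distributions killed by all the $A_i^m$ form a finite-dimensional space $\mathcal P$ of polynomials. If the lemma fails, there are functions $h_k$ whose norm on $B$ and distance from $\mathcal P$ both equal one, and whose differences tend to zero locally uniformly.

Extrapolation along the flows of the $A_i$ bounds the $h_k$ on every compact set. On $N$ equally spaced points of a flow line, $h_k$ is within $o(1)$ of a bounded polynomial of degree less than $m$. So consecutive values differ by at most $C/N+o(1)$. The $h_k$ are therefore asymptotically equicontinuous, and a subsequence converges uniformly on $B$ to an element of $\mathcal P$. This is a contradiction.
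\end{proof}

\subsubsection{Finite type}

\begin{fac}[\cite{Ta}; see also \cite{Kr,OW}]\label{tanaka}
Let $\fn$ be a Carnot algebra and $\mathfrak d_0$ a Lie algebra of graded derivations. Suppose no rank one element of $\mathfrak d_0\otimes\mathbf C$ vanishes on $[\fn,\fn]$. Then the smooth contact vector fields with horizontal derivative in $\mathfrak d_0$ form a finite-dimensional space of polynomial fields.
\end{fac}

\section{Cubic Terms Are Rigid}

Fix a projection $P:V\to U$ and put $y=P\pi x$. Words are formed from lifts $X_i\in\fg$ of a basis of $U$, each of weight one.

\begin{prop}\label{cubic}
Let $\fn$ be a Carnot algebra with first layer $U$ which has $\mathfrak u$ as a quotient. If $S(x,\alpha)\approx e$ for all words closed in $N$, then $\fn$ has step at most two.
\end{prop}

The hypothesis does not depend on the basis, since a segment can be approximated by $R^\eta$ short words. For the rest of this section we assume that $t(a,b,c)=[a,[b,c]]$ is not zero on $U$. We shall find a coordinate of $u$ that is $O(|t|^{1-c})$ along $U$, contrary to the definition of $U$.

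\subsection{A canonical filtration}

We adapt Kempf's optimal destabilizing flag \cite{Ke}. Let $U_0$ be the space of vectors that kill $t$ in all three slots. Call a real filtration $e$ of $U/U_0$ \textbf{feasible} if $t(a,b,c)=0$ whenever $e(a)+e(b)+e(c)>0$. Among feasible filtrations, minimize $\sum\exp(-e_i)$, where the $e_i$ are the weights.

Every vector of an adapted basis occurs in a nonzero entry of $t$, so minimizing sequences are bounded and a minimizer exists. It is unique by strict convexity, because two filtrations have a common adapted basis. The complex minimizer is real for the same reason. Extend $e$ to $U$ by giving $U_0$ a weight larger than all the others.

Let $\bar\fn$ be the Carnot algebra obtained by grading each layer of $\fn$ by the filtration that $e$ generates. Let $\bar t$ be its triple bracket, and let $\fn^*$ be its quotient by the ideal generated by $U_0$. A \textbf{block} consists of the basis vectors of one $e$-weight.

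\begin{lem}\label{kempf}
Graded automorphisms of $\fn$ and of $\bar\fn$ preserve the filtration $e$. The block diagonal derivations of $\fn^*$ satisfy the hypothesis of Fact \ref{tanaka}.
\end{lem}

\begin{proof}
The radical of $\bar t$ is $U_0$, since otherwise one weight could be raised. Let $e'$ be the minimizer for $\bar t$. It is invariant under the $e$-grading, so it has a homogeneous adapted basis. Then $(1-\epsilon)e+\epsilon e'$ is feasible for $t$ when $\epsilon$ is small. Since $e$ is feasible for $\bar t$, convexity gives $e'=e$. This proves the first claim.

Suppose $\ell\otimes Y$ is a block diagonal complex derivation that vanishes on $[\fn^*,\fn^*]$. Then $Y$ commutes with $\ker\ell$ and with $[\fn^*,\fn^*]$. As $Y$ is not in the radical, $\ell(Y)=0$. Choose a homogeneous basis that contains $Y$ and has a single vector $X$ outside $\ker\ell$. Then $e(X)=e(Y)$. By the Jacobi identity, a nonzero entry of $\bar t$ that involves $Y$ has $X$ in both other slots. We may therefore raise $e(Y)$ by $2\epsilon$ and lower $e(X)$ by $\epsilon$. This lowers the sum, which is impossible.
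\end{proof}

\subsection{The off-diagonal entries}

Take the $X_i$ adapted to $e$, and let $y_j$ be the corresponding coordinates of $y$. Choose $C_0$ with $|y(x,e^{tX_i})|\le C_0|t|/2$.

\begin{lem}\label{tilt}
For all small $\tau>0$, the weights $w_i=1+\tau e_i$ satisfy $|y_j(x,e^{tX_i})|\le C_0t^{w_j/w_i}$ for $t\ge1$.
\end{lem}

\begin{proof}
Consider first an ordinary blow-down of $y$. By hypothesis it lifts to a Lipschitz map $N\to N$. It is also the first layer of a biLipschitz embedding of $\exp\mathfrak u$. So its differential is an automorphism almost everywhere. By Lemma \ref{kempf} and Fubini's theorem, $y_j$ is constant along $X_i$ when $e_j<e_i$. As in Fact \ref{char}, it is then constant along the ideal generated by $X_i$. We deduce the following statement.

\smallskip\noindent
$(\dagger)$ \emph{If rescalings of one block of $y$ converge to a linear map $B$ along words in the same block, then $B$ is invertible.}
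\smallskip

Indeed, let the block have weight $a$. Pass to a blow-down and restrict it to the subgroup generated by $U_{\ge a}$. Its differential maps $U_{\ge a}$ injectively into itself and induces $B$ on $U_{\ge a}/U_{>a}$.

Now suppose the lemma fails for $\tau_n\to0$. Let $R_n$ be the first scale at which equality holds, with $t=R_n^{w_i}$. Then $e_j<e_i$, and $\Lambda_n=R_n^{\tau_n}$ is bounded away from one. In particular $R_n\to\infty$. Rescale source and target by $R_n$, using the weights $w$. Along a subsequence the rescaled algebras converge. The limit is $\bar\fn$ if $\Lambda_n\to\infty$, and a copy of $\fn$ otherwise.

The rescaled $y_j$ are uniformly H\"older along the generators, with exponents tending to one. A word closed in the limit group can be closed in the $n$th group by adding a word of length $o(1)$. The hypothesis then applies, with error $R_n^{-c+O(\tau_n)}$. So a limit of $y$ lifts to a Lipschitz self-map of the limit group.

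Its differential is invertible almost everywhere. If $\Lambda_n$ is bounded, this was shown above. If $\Lambda_n\to\infty$, the entries with $e_j>e_i$ vanish, and the diagonal blocks are invertible by $(\dagger)$. By Lemma \ref{kempf}, the limit of $y_j$ is constant along $X_i$ for $e_j<e_i$. This contradicts the equality at scale $R_n$.
\end{proof}

Apply the lemma with $2\tau$, and from now on use the weights $w$ given by $\tau$. At scale $R$, the rescaled $y_j$ is Lipschitz along $X_i$ if $e_i=e_j$, and it is negligible in $C^{7/8}$ otherwise. For small $\tau$, the closing argument above shows that words closed in $\bar N$ have lifts that close up to negligible error.

We now discard the generators and coordinates in $U_0$. The closing property passes to $N^*$. Indeed, by Fact \ref{char}, a conjugate of a $U_0$-segment has an image that is negligibly close to a backtracking path.

\subsection{The diagonal entries}

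Fix $x$ and view $y$ as a function on $F$, graded by $w$, with homogeneous dimension $Q$. Let $a(g)$ be the block diagonal part of the bounded matrix $(X_iy_j)$. Fix a smooth, compactly supported probability density $\varphi$ that is positive on the unit ball. Put
\[
a_R(g)=\int a(g\delta_Rh)\varphi(h)\,dh,\qquad b(g,R)=\sup_\psi\Big|\int a(g\delta_Rh)\psi(h)\,dh\Big|.
\]
Here $\psi$ has mean zero, is supported in a fixed large ball, and has $C^m$ norm at most one. The integer $m$ is large in terms of $Q$.

\begin{lem}\label{decay}
There are $C,\kappa>0$ with $b(e,R)\le CR^{-\kappa}$ for all $x\in\Omega$ and $R\ge1$.
\end{lem}

\begin{proof}
\textbf{Step 1: an extreme derivative.} Let $A_0$ have the largest Euclidean norm among all limits of $a_R(e)$, as $R\to\infty$ and $x$ varies. (Extreme derivatives are also used in \cite{Ki,MST}.) Given $\epsilon>0$, choose $r_0$ with $|a_{r_0}|^2\le|A_0|^2+\epsilon$ everywhere. Then
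\[
|a_{r_0}-A_0|^2\le\epsilon+2\langle A_0-a_{r_0},A_0\rangle .
\]
Smooth averages of $a$ and of $a_{r_0}$ at scale $R$ differ by $O((r_0/R)^{1/2})$. Hence
\begin{equation}\label{bessel}
R^{-Q}\int_{B(g,R)}|a_{r_0}-A_0|^2\le C\big(\epsilon+|a_R(g)-A_0|+(r_0/R)^{1/2}\big).
\end{equation}
In particular $A_0$ occurs as a linear limit of rescalings of $y$. By $(\dagger)$ it defines an automorphism of $N^*$. Moreover, for every $\Lambda$ there are points $x$ and arbitrarily large $R_0$ with
\begin{equation}\label{top}
|a_R(g)-A_0|+b(g,R)<\Lambda^{-1}\quad\text{for }\Lambda^{-1}\le R/R_0\le\Lambda,\ |g|\le\Lambda R_0.
\end{equation}
A bounded translation of $x$ changes $y$ negligibly at scale $R_0$. By minimality and Baire's theorem, a dense set of points $x$ satisfies (\ref{top}) for arbitrarily large $R_0$.

\textbf{Step 2: a stopping region.} Take $r_1$ and $\Lambda$ very large in terms of $\epsilon$ and $r_0$. Assume (\ref{top}), with $R_0>\Lambda r_1$. Put $\varrho(g)=R^*+|g|^2/R_0$, where $R^*\ge r_1$ is least such that
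\[
|a_R(g)-A_0|\le\epsilon\qquad\text{whenever }\varrho(g)\le R\le R_0.
\]
Fix $\kappa<1/8$ smaller than the exponents of all negligible errors below. Define
\[
\theta(s)=\max(s^\kappa,s^{2Q}),\qquad B=\sup_{g,R}\frac{b(g,R)}{(R/R_0)^\kappa+\theta(\varrho(g)/R)}.
\]
We claim that $B=o(\epsilon)$ as $\epsilon\to0$, uniformly in $x$ and $R_0$.

Granting this, fix a small $\epsilon$. Summing over dyadic scales gives $|a_R(g)-A_0|\le\Lambda^{-1}+CB<\epsilon$ throughout the region. Thus $R^*=r_1$. Letting $R_0\to\infty$ proves the lemma on a dense subset of $\Omega$, and hence everywhere.

\textbf{Step 3: blowing up.} Suppose instead that $B\ge c\epsilon$ along a sequence $\epsilon\to0$. Choose $(g,R)$ where the ratio is at least $B/2$. Put $\beta=b(g,R)$ and $s=\varrho(g)/R+R/R_0$. By (\ref{top}) and the boundedness of $b$, we have $R\le R_0/\Lambda$ and $\varrho(g)\le R_0$. We also have $c\epsilon\,\theta(s)\le\beta\le C$.

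By (\ref{bessel}), the mean square of $a_{r_0}-A_0$ on any fixed multiple of $B(g,R)$ is $O(D)$, where
\[
D=\epsilon\max(1,s)^Q=O(\sqrt\epsilon).
\]
So $\beta\to0$ and $A:=a_R(g)\to A_0$. Since $\beta\ge c\epsilon(r_1/R)^\kappa$, negligible errors are $o(\beta)$.

Rescale so that $(g,R)$ becomes $(e,1)$. For bounded $h$, the definition of $B$ gives
\begin{equation}\label{growth}
b(h,r)\le C\beta\,\frac{\theta(s/r)}{\theta(s)}\quad(r\le1),\qquad b(e,r)\le C\beta r^\kappa\quad(r\ge1).
\end{equation}
The first bound is at most $C\beta r^{-2Q}$. Splitting a test function into dyadic frequencies shows that $(a-A)/\beta$ is locally bounded in the dual of $C^{m-1}$. A subsequence converges in the dual of $C^m$ to a distribution $\dot a$. This limit is not constant, because $b(e,1)=\beta$. Put $\zeta=y-A\pi$. Modulo constants, $\zeta/\beta$ converges to a distribution $\dot y$ with horizontal derivative $\dot a$.

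\textbf{Step 4: the quadratic terms.} Let $\mathcal E(r)$ bound the local $L^2$ norm of the smooth averages of $a-A$ at scale $r$. Fix $0<\nu<1$. For $r\ge\nu\min(1,s)$, the bound (\ref{growth}) gives $\mathcal E(r)\le C_\nu\beta r^{-\kappa}$. For all $r$ we have $\mathcal E(r)^2\le CD+C\min(1,r_0/(rR))$. Since $\min(1,s)^{1/4}D\le C\beta$, it follows that
\[
\int_0^1r^{1/4}\mathcal E(r)^2\,\frac{dr}r\le C_\nu\beta^2+C\nu^{1/4}\beta+o(\beta).
\]
As $\nu$ is arbitrary, this integral is $o(\beta)$.

The difference between the mollifications of $\zeta_j$ at scales $r$ and $2r$ has local $L^2$ norm $O(r^{w_j}\mathcal E(r))$. Its derivatives in the same block are $O(\mathcal E(r))$. The off-diagonal contributions have negligible sum. Interpolating and summing over $r$, we obtain for every word $\alpha$
\[
\int_{|h|\le C}\|\zeta(h\alpha(\cdot))-\zeta(h)\|^2_{H^{3/4}}\,dh=o(\beta).
\]

\textbf{Step 5: the linear equation.} Let $\alpha$ be closed in $N^*$. Expand the lift of $A\pi\alpha+\zeta(h\alpha)$ in powers of $\zeta$. The whole lift is negligible, the term of order zero does not depend on $h$, and the terms of order at least two are $o(\beta)$ in $L^1_{\rm loc}$. Hence the first variation of the lift at $A_0$, in the direction $\dot y(h\alpha)$, does not depend on $h$.

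Convolve $\dot y$ on the left with a test function of mean zero. The result is smooth, and its first variation vanishes on all closed words. After composition with $A_0^{-1}$, it is therefore the first layer of a contact field on $N^*$ with block diagonal horizontal derivative. By Lemma \ref{kempf} and Fact \ref{tanaka}, it is a polynomial of bounded degree. So $\dot a$ is a polynomial. The second bound in (\ref{growth}) forces it to be constant, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cubic}]
By Lemma \ref{decay}, $a_R(e)$ converges uniformly at a polynomial rate. The limit is continuous and invariant, so it equals its mean, the identity. At scale $R$, the horizontal derivatives of $y-\pi$ are thus negligible as distributions. Since $y-\pi$ is uniformly H\"older, it is itself negligible. Take $j$ with $e_j$ least. Then $u_j(x,e^{tX_i})=O(|t|^{1-c})$ for every $i$, using Lemma \ref{tilt} for the generators in $U_0$. By Fact \ref{char} this contradicts the definition of $U$.
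\end{proof}

\section{Lowering a Weighting}

\subsection{Definitions}

Fix an admissible weighting, a number $k>0$, and a subspace $\Xi\subset\fk^*$ that vanishes on $\fk_{>k}$. Fix also a subspace $I\subset\fk_{k/2}\cap\fh_{k/2}\cap\fz_2$. If $I\ne0$, we require that $\Xi=\mathbf R\xi$, that $\omega=\xi[\cdot,\cdot]$ is nondegenerate on $I$, and that $[\fh,I]\subset\gamma_3\fh$.

Define $\lambda:\fh\to I$ by $\omega(\lambda Y,P)=\xi[Y,P]$ for $P\in I$. It vanishes on $\gamma_2\fh$ and on $q(\fl_{>k/2})$. We assume that
\[
\xi[Y,Y']=\omega(\lambda Y,\lambda Y')\qquad\text{for }\xi\in\Xi,\ Y\in\fk_a,\ Y'\in\fk_{k-a}.\tag{H}
\]

View $\Xi$ and $\lambda$ as homogeneous maps on $\bar\fk$, of weights $k$ and $k/2$. Let $J$ be the largest ideal of $\bar\fl$ inside $\bar\fk$ that is killed by $\Xi$, and let $M=\bar\fk/J$. Its weights lie in $[0,k]$. By (H), the only bracket in $M$ is the central one given by $\omega(\lambda\cdot,\lambda\cdot)$.

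\begin{defi}
Let $0<a<k$. An element $Z\in\fl_a^0$ is \textbf{free of weight $a$} in either of two cases.

{\rm(I)} $\Xi$ vanishes on $[Z,\fk_{k-a}]$.

{\rm(II)} $2a<k$, and there is $Z'\in\fl^0_{2a}$ with $\xi[Z,[Z,Y]]=\xi[Z',Y]$ for all $\xi\in\Xi$ and $Y\in\fk_{k-2a}$.
\end{defi}

\begin{prop}\label{lower}
For all small $\epsilon>0$ there is an admissible weighting $\fl'_a\subset\fl_a$, with weights changed by $O(\epsilon)$, which has the following properties. Put $k'=(1-\epsilon)k$.

{\rm(i)} $\fg_a\subset\fg'_{(1-\epsilon)a}$, and $pZ\in\fg'_a$ whenever $Z$ is free of weight $a$.

{\rm(ii)} An element of $\fk$ of weight $b$ keeps its weight if its class lies in $J$. Otherwise its new weight is at most $(1-\epsilon)b$.

{\rm(iii)} $\Xi$ vanishes on $\fk'_{>k'}$, and $I\subset\fk'_{k'/2}$.
\end{prop}

Let $F$ be free on finitely many elements $X_i\in\fl_{a_i}$ whose classes span $\bar\fg$. We include free elements whose classes span all such classes, and any other elements needed below. Let $\phi:F\to L$ be the natural map. Define $v(x,g)\in M$ as the image of
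\[
\delta_R^{-1}\big(\phi(\delta_Rg)^{-1}\sigma(x,p\phi\delta_Rg)\big).
\]
Writing $xg$ for the corresponding translate of $x$, we have
\begin{equation}\label{coc}
v(x,gh)\approx\big(\Ad(h)^{-1}v(x,g)\big)\cdot v(xg,h).
\end{equation}
If $X\in\ff$ has weight $a$, admissibility at scale $R|t|^{1/a}$ bounds the component of weight $b$:
\begin{equation}\label{hol}
|v_b(x,e^{tX})|\le R^{o(1)}|t|^{b/a}\qquad(R^{-\eta}\le|t|\le R^\eta).
\end{equation}
Call $Z\in\ff$ \textbf{tame} if $\lambda v(x,e^{tZ})\approx0$ and each $\xi v(x,e^{tZ})$ is negligibly close to a polynomial in $t$ of bounded degree.

\subsection{Free elements are tame}

\begin{lem}\label{hofer}
If $Z$ is free, then $\lambda v(x,e^{tZ})\approx0$.
\end{lem}

\begin{proof}
Assume $I\neq0$ and normalize $k=2$. If the weight $a$ of $Z$ is less than one, the Lipschitz bound suffices. So let $1\le a<2$. We are then in case (I), and $\lambda qZ=0$.

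Lift a basis $P_1,\dots,P_{2n}$ of $I$ to elements $\tilde P_i\in\fl^0_1$, and put $X_i=\tilde P_i-P_i\in\ker q$. The $X_i$ and $Z$ fix both $\lambda$ and $\xi$ on $M$. On the group they generate, $(\lambda v,\xi v)$ is therefore a Heisenberg-valued cocycle up to negligible error. Its first layer is the rescaling of $y=\lambda\pi x$. By (\ref{hol}) and subdivision into $R^\eta$ pieces, $\xi v$ is negligibly close to the symplectic area swept out by $y$. So words closed in $F$ have negligible area.

Since $[\fh,I]\subset\gamma_3\fh$ and $G_\infty=H_\infty$, we have $[\fg,pX_i]\subset\gamma_3\fg$. The brackets $[X_i,X_j]$ and $[X_i,Z]$ have weight less than three. By Fact \ref{char}, $y$ is negligible along the whole commutator subgroup, and Lemma \ref{period} applies.

Regard $y$ as a function of $(s,t)\in\mathbf R^{2n+1}$ through $e^{s_1X_1}\cdots e^{s_{2n}X_{2n}}e^{tZ}$. After a negligible smoothing, it is Lipschitz in $s$ and $1/a$-H\"older in $t$, with moderate constants. Lemma \ref{period}, applied to coordinate rectangles, gives $y^*\omega\approx\omega_0$ as distributions. Here $\omega_0$ is the form $\omega$ in the variables $s$.

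Let $y_r$ be the mollification at scale $r$ in $s$ and $r^a$ in $t$, where $r=R^{-\eta}$. Young's estimate gives, as in the commutator argument of \cite{CET},
\[
y_r^*\omega\approx\omega_0+d\beta,\qquad|\beta(\partial_s)|\le R^{o(1)}r,\qquad|\beta(\partial_t)|\le R^{o(1)}r^{2-a}.
\]
Since $\dim I=2n$, each coordinate $y^j$ satisfies $dy^j_r\wedge(y_r^*\omega)^n=0$. Thus
\[
dy_r^j\wedge\omega_0^n\approx d\Big(dy_r^j\wedge\beta\wedge\sum_{i<n}\omega_0^i\wedge(y_r^*\omega)^{n-1-i}\Big).
\]
The form in parentheses is at most $R^{o(1)}r^{2-a}$. Hence $\partial_ty$ is negligible as a distribution. H\"older continuity makes the increments of $y$ in $t$ uniformly negligible.
\end{proof}

\begin{lem}
Free elements are tame.
\end{lem}

\begin{proof}
In case (I), $\xi v(x,e^{tZ})$ is additive up to negligible error, by (\ref{coc}) and Lemma \ref{hofer}. Subdivision into $R^\eta$ pieces bounds it by $R^{\eta(1-k/a)+o(1)}$.

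In case (II), work on the free nilpotent group on $Z$ and $Z'$. By Fact \ref{char}, $\lambda v$ is negligible along the ideal generated by $Z$. So $\lambda v(g)\approx z(t')$, where $t'$ is the $Z'$-coordinate of $g$ and $z(t')=\lambda v(e^{t'Z'})$. The curve $z$ is either negligible or H\"older with exponent greater than $1/2$. Put
\[
h(g)=\xi v(g)-\tfrac12\int_0^{t'}\omega(z,dz).
\]
Take difference quotients at step $R^{-\eta}$ in (\ref{coc}), and use (\ref{hol}). As distributions,
\[
Zh\approx-\xi[Z,v],\qquad Z\xi[Z,v]\approx-\xi[Z,[Z,v]],\qquad Z'h\approx-\xi[Z',v].
\]
Therefore $(Z^2+Z')h\approx0$.

The operators $Z^2\pm Z'$ are hypoelliptic \cite{Ho}. So they have homogeneous fundamental solutions that are smooth away from the identity \cite{Fo}. Given a test function $\psi$, solve $(Z^2-Z')\Psi=Z^m\psi$ by convolution. Since $Z^m\psi$ has many vanishing moments, $\Psi$ decays to any prescribed order when $m$ is large. Cut $\Psi$ off at radius $R^\eta$ and pair it with the equation. As $h$ grows polynomially, we find $Z^mh\approx0$ as a distribution. By H\"older continuity $\Delta^m_{tZ}h\approx0$ uniformly, so $Z$ is tame.
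\end{proof}

The next lemma is a quantitative form of the Mautner phenomenon.

\begin{lem}\label{ideal}
The tame elements form an ideal. On the corresponding subgroup, every component of $v$ of positive weight is negligibly close to a polynomial of bounded degree.
\end{lem}

\begin{proof}
By (\ref{coc}) and Lemma \ref{poly}, the tame elements form a subalgebra on which $\xi v$ is nearly polynomial. Let $Z$ be tame and let $X$ be a generator. Apply Lemma \ref{poly} on the free nilpotent group with generators $R^\eta Z$ and $R^{-\eta}X$. High differences along the first generator are negligible by tameness. Along the second they are negligible by (\ref{hol}). The function $\lambda v$ is negligible along both. Hence $[X,Z]$ is tame.

The dual of $M$ is spanned by the components of $\lambda$ and the functionals $\xi\circ\ad X_{i_1}\cdots\ad X_{i_n}$. Suppose $\ell v$ is nearly polynomial, where $\ell$ has weight $b$, and let $X$ have weight $a<b$. For $g$ in the tame subgroup, (\ref{coc}) and (\ref{hol}) express $\ell[X,v(g)]$ as a fixed combination of the values $t^{-1}\ell v(ge^{jtX})$. With $t=R^{-\eta}$ the error is negligible. Each of these values is nearly polynomial in $g$, by normality and (\ref{coc}). Induction finishes the proof.
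\end{proof}

\subsection{Proof of Proposition \ref{lower}}

Let $Z$ be homogeneous of weight $a$ in the ideal generated by the free elements. By Lemma \ref{ideal} and (\ref{hol}), the part of $v(x,e^{tZ})$ of positive weight is negligibly close to $\sum_{j\ge1}t^js_j$, with $s_j\in M_{ja}$. Comparing coefficients in (\ref{coc}) gives $js_j\approx-[Z,s_{j-1}]$ for $j\ge2$. So in $\bar L/J$ we have
\begin{equation}\label{line}
\sigma_R(x,e^{tZ})\approx e^{t\hat Z}m_0,\qquad\hat Z=Z+s_1,\quad m_0=m_0(x,t)\in M_0.
\end{equation}
Comparing scales shows that $\hat Z$ converges polynomially fast to a continuous function $\hat Z(x)$. For fixed $g\in G$ we have
\[
\sigma(xg,h)=\sigma(x,g)^{-1}\sigma(x,h)\sigma(xh,h^{-1}gh).
\]
At scale $R$, the last factor has negligible components in positive weights. It follows that $\hat Z(xg)=\sigma(x,g)^{-1}\hat Z(x)$, where $L$ acts through its quotient of weight zero. By Lemma \ref{hull}, $\hat Z$ is constant and commutes with $M_0$.

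Multiplying instances of (\ref{line}), we see that the group $\hat A$ generated by the $\hat Z$ maps isomorphically onto a normal subgroup $A$ of $\bar G$. Moreover $\sigma_R(x,h)\approx\hat hm_0$ for $h\in A$.

For $g\in\bar G$ and $h\in A$, the cocycle identity now shows that
\[
\widehat{(ghg^{-1})}{}^{-1}\,\sigma_R(x,g)\,\hat h
\]
is moderate for $|h|\le R^\eta$. It is polynomial in $h$, so its derivative at the identity is negligible. This is an affine condition on $v(x,g)$, with a fixed linear part. Hence $\sigma_R(x,g)$ is negligibly close to the normalizer of $\hat A$, and this normalizer maps onto $\bar G$.

Let $\fa\subset\fb\subset\bar\fl$ be the preimages of the Lie algebras of $\hat A$ and of its normalizer. Then $\fa\cap\bar\fk=J$, and $\fb$ contains $\bar\fk_0$ and $\bar\fk_{\ge k}$. It also contains $I$, because $I\subset\fz_2$ and $\lambda$ vanishes on $\fa_{k/2}$. Choose an adapted basis of $\fl$ compatible with $\fa$, $\fb$ and $\fk$, with the vectors outside $\fb$ taken in $\fk$. Give a basis vector of weight $b$ the new weight
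\[
b\ \text{ in }\fa,\qquad(1-\epsilon)b\ \text{ in the rest of }\fb,\qquad b-\epsilon k\ \text{ outside }\fb.
\]
This is a weighting for small $\epsilon$, since $\fa$ is an ideal of $\fb$ and no vector of $\fk$ loses more than $\epsilon k$. Properties (i)--(iii) are immediate.

It remains to check admissibility along basis directions. For directions in $A$, use (\ref{line}) at scale $R$: the components of positive weight outside $\fa$ are negligible. For the other directions, use the scale $R^{1-\epsilon}$: the components outside $\fb$ are negligible. \qed

\section{Proof of the Main Theorem}

We may assume that $\fh$ satisfies $(*)$. If $\fg$ does, we first apply that case to a coarse inverse of $f$.

\subsection{The initial weighting}

The mean of $\sigma$ splits $\fl/[\fl,\fl]$ as $V\oplus V'$, where $V'$ is the image of $\fk$. Give the weight $1-(r-i)\epsilon_0$ to $V^i$ for $0\le i\le r$, and to $V'\cap q^{-1}(V^{i+1})$ for $-1\le i\le r$. These generate a weighting of $\fl$, which we call \textbf{initial}. For small $\epsilon_0$ it satisfies $\fl_{>j}=\gamma_{j+1}\fl$ for integers $j$, and $q(\fl_a)=\fh_a$.

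This weighting is admissible. Along a generator of weight $a$, the bounds on $\fl/[\fl,\fl]$ hold by the definition of the $V^i$. Every other coordinate has weight $b>a$. Its growth $n(t)$ satisfies $n(2t)\le2n(t)+Ct^{b/a}$ by induction on $b$, and so $n(t)\le Ct^{b/a}$.

\begin{lem}\label{init}
For the initial weighting, the image of $\bar\fk$ in $\bar\fh$ is the subalgebra generated by $U$.
\end{lem}

\begin{proof}
Let $\fc\subset\bar\fh$ be the ideal generated by $U$. It lies in the image, by Lemma \ref{lift}. Modulo $\fc$ the rescaled displacement tends to zero. So a limit of $q\sigma_R$ follows one-parameter subgroups along the generators, and is a homomorphism $\bar G\to\bar H/\exp\fc$. Its composite with $\bar L\to\bar G$ agrees with $q$ on generators. Hence the image of $\bar\fk$ is exactly $\fc$.

It remains to show that $[\bar\fh,U]\subset[\fc,\fc]$. If not, take a homogeneous functional of weight $k>1$ that kills $[\fc,\fc]$ but not $[\bar\fh,U]$. Let $\Xi$ be spanned by its pullback, and let $I=0$. Then (H) holds, and the lifts of $U$ are free of weight one. Proposition \ref{lower} and Lemma \ref{lift} give $\pi\fk'_1\supset U$. So $J_1$ maps onto $U$, contrary to the choice of the functional.
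\end{proof}

\subsection{Regular weightings}

From now on all weightings are admissible and are contained in the initial one. They come with data $k,\Xi,I$ as in Section 4.1, except that (H) is not assumed. We allow $I\ne0$ only when $k\le2$.

For $Y\in\fk$, let $\mu(Y)$ be its weight in $(\fk_a)$ and $w(Y)$ its weight in $(\fh_a)$. Let $w^+(Y)=k/2$ if $\lambda Y\ne0$. Otherwise let $w^+(Y)$ be the largest $j$ with $Y\in\gamma_j\fh$. Both $\mu$ and $w$ are at most $w^+$. Let $\fc_j$ be the span of the $j$-fold brackets of elements of $\fk_1$.

\begin{defi}
The weighting is \textbf{regular} with constant $\delta\in(0,1/k)$ if
\begin{gather}
w\ge\min(\mu+\delta k,\,w^+,\,k)\quad\text{on }\fk,\label{r1}\\
\fk_{j-\delta k}\cap\gamma_j\fh\subset\fc_j+\gamma_{j+1}\fh\quad\text{for integers }1\le j<k.\label{r2}
\end{gather}
\end{defi}

By Lemma \ref{init}, the initial weighting is regular with $I=0$, for any $k$ and small $\delta$.

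If $w(Y)>\mu(Y)$, the class of $Y$ is central in $\bar\fk$. So in a regular weighting, $\bar\fk_{<k}$ is spanned by central classes and the classes of $I$ and of the $\fc_j$. In particular, when $I=0$, condition (H) can fail only if $k\ge2$ is an integer and $\Xi(\fc_k)\ne0$.

\begin{lem}\label{nocubic}
Suppose the weighting is regular, $k\geq3$ and $\pi\fk_1=U$. Then $\fc_3\subset\fk_{>3}$.
\end{lem}

\begin{proof}
Choose $P_i\in\fk_1$ lifting a basis of $U$, and let $\fn\subset\bar\fk$ be the Carnot algebra they generate. It maps onto $\mathfrak u$. By (\ref{r1}) the $P_i$ have lifts $\tilde P_i\in\fl_1^0$. The elements $X_i=\tilde P_i-P_i$ centralize $\fk$.

Along words in the $X_i$, the $\bar K$-valued version of $v$ is thus an untwisted cocycle. Modulo central classes, its part of weight at most one is $y$. By subdivision, its components of higher weight are given by the horizontal lift of $y$, up to negligible error. So words closed in $F$ have $S(x,\alpha)\approx e$.

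An element of $\ker(\ff\to\fn)$ of weight $j$ maps into $\gamma_{j+1}\fg$. By Fact \ref{char} and Lemma \ref{period}, the hypothesis of Proposition \ref{cubic} holds. Hence $\fn$ has step at most two.
\end{proof}

\begin{lem}\label{keep}
Suppose the weighting is regular and satisfies {\rm(H)}. If $k>2$, suppose also that $\pi\fk_1=U$. Then the weighting of Proposition \ref{lower} is regular for $k'$. It has the same constant $\delta$ if $\pi\fk_1'=\pi\fk_1$. This equality holds when $I=0$, $k>1$ and $\pi\fk_1=U$.
\end{lem}

\begin{proof}
In the last case the lifts of $\fk_1$ are free of weight one, by (H). The equality then follows from Lemma \ref{lift}.

Let $Z\in\fl^0_b$ with $b\le k$. We claim that $qZ\in\fh'_{(1-\epsilon)b}$, and that $qZ\in\fh'_b$ if $Z$ is free. By Lemma \ref{lift}, $pZ$ has a lift in $\fl^0$ of the required new weight. That lift differs from $Z$ by some $D\in\fk_b\cap\gamma_2\fh$. If $b=k$, then $D\in\fk'_{k'}$ by construction. If $b<k$, then $D\in\fh_{>b}$ by (\ref{r1}), after we subtract an element of $\fc'_b$ when $b\ge2$ is an integer. This proves the claim.

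Now let $Y\in\fk$ and $b=w(Y)$. If (\ref{r1}) is strict at $Y$, it persists for small $\epsilon$. The claim settles three further cases: $b=k$; $b=k/2$ with $\lambda Y\ne0$; and $b=\mu(Y)+\delta k$ with the class of $Y$ outside $J$. In the two remaining cases we show that a lift of $Y$ is free of weight $b$.

First suppose that $b=w^+(Y)<\mu(Y)+\delta k$ is an integer and $\lambda Y=0$. By (\ref{r2}) and (\ref{r1}), $Y\in\fc_b+\fh_{>b}$. So the lift is free by (H).

Next suppose that $b=\mu(Y)+\delta k$, that the class of $Y$ lies in $J$, and that $\pi\fk'_1=\pi\fk_1$. Let $Y'\in\fk_{k-b}$. By (\ref{r1}) and (\ref{r2}), we can move $Y'$ into $\fh_{k-\mu(Y)}$ by subtracting elements of $I$ and of some $\fc_j'$, of weight at least $k-b$. An element of $\fh_{k-\mu(Y)}$ pairs trivially with $Y$ under $\xi[\cdot,\cdot]$, because $J$ is an ideal. So does the element of $\fc'_j$, whose class lies in $J$. The element of $I$ is needed only when $b\ge k/2$, and then $\lambda Y=0$. So the lift is free.

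If $\pi\fk'_1\ne\pi\fk_1$, then $k\le2$. In the last case the inequality $w>\mu$ still persists, so (\ref{r1}) and (\ref{r2}) hold with a smaller constant.
\end{proof}

We shall apply Zorn's lemma to pairs consisting of a weighting and a number $k$, with $\delta$ and $\pi\fk_1$ fixed. Along a decreasing chain each subspace $\fl_a$ stabilizes. So the intersection, paired with the infimum of the $k$, is again regular. Members of the chain approximate its weights arbitrarily well. It is therefore admissible, provided that $k$ and the weights of $\fg$ stay bounded away from zero.

\subsection{The kernel is almost of step two}

\begin{prop}\label{almost}
There is a homomorphism $\chi$ from $L$ to a vector space such that $\chi\sigma(x,g)=O(|g|^\epsilon)$ for every $\epsilon>0$, and $[\fk,[\fk,\fk\cap\ker\chi]]=0$.
\end{prop}

\begin{proof}
\textbf{Step 1.} Start from the initial weighting, with $\Xi=\fk^*$, $I=0$ and $k$ large. Take a minimal regular pair subject to $k\ge2$, $\pi\fk_1=U$ and $\fg_{\delta k}=\fg$. If $k>2$, Lemma \ref{nocubic} gives (H), and Lemma \ref{keep} contradicts minimality. So $k=2$ and $\fk_{>2}=0$. Call this the \emph{middle} weighting. Its subspace $\mathfrak d=\fc_2$ is central in $\fh$.

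Continue in the same way with $\Xi=\mathfrak d^\perp$ and $k\ge1$. Now (H) always holds, so we reach $k=1$ and $\fk_{>1}\subset\mathfrak d$. Let $C\subset\fk_1$ be a lift of $U$. Then $[\fh,C]\subset\mathfrak d$, so $C\subset\fz_2$. The space $C$ also has weight one in the middle weighting. Hence
\[
[\fh,C]\subset\mathfrak d=[C,C]\subset[\fz_2,\fz_2].
\]

\textbf{Step 2.} Return to the middle weighting. Take any functional on $\fk\cap\gamma_3\fh$, and extend it to $\xi\in\fk^*$ as follows. If $\mathfrak d\cap\gamma_3\fh=0$, let $\xi$ vanish on $\mathfrak d$ and take $I=0$. Otherwise $(*)$ gives $[\fh,C]\subset\gamma_3\fh$. In that case take any extension, and let $I\subset C$ be a complement to the radical of $\xi[\cdot,\cdot]$ on $C$. Put $\Xi=\mathbf R\xi$.

Every regular pair below the middle one satisfies (H). For $k=2$ this holds by the choice of $I$. For $k<2$ it holds because the classes of $\fc_1$ have weight greater than $k/2$.

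Choose such a pair with $\dim\pi\fk_1$ least, and fix its constant $\delta$. Let $a_i$ be the weights of $\fg$, and put
\[
\Pi=k\prod_i\min(a_i/k,1).
\]
Among the smaller regular pairs for which $\Pi$ has not decreased, take a minimal one. Zorn's lemma applies because $\Pi\le k$ and $\Pi\le a_i$.

No free element $Z$ of weight $a$ can now have $pZ$ of weight exactly $a$. Otherwise Proposition \ref{lower} would lower $k$ without lowering $\Pi$.

\textbf{Step 3.} Let $Y\in\fk$ have $w(Y)=a<k$, and let $Z\in\fl^0_a$ be a lift. Then $pZ$ has weight exactly $a$. Otherwise Lemma \ref{lift} would put $Y$ in $\fh_{>a}+(\fk_a\cap\gamma_2\fh)$, which equals $\fh_{>a}$ by (\ref{r1}). So $Z$ is not free, and in particular
\begin{equation}\label{pair}
\xi[Y,\fk_{k-a}]\ne0.
\end{equation}
The radical of $\xi[\cdot,\cdot]$ on $\fk$ therefore lies in $\fh_k$.

Suppose $a<k/2$. The functional $\xi\circ(\ad Y)^2$ vanishes on this radical, since $[Y,[Y,\fh_k]]\subset\fk_{>k}$. So it equals $\xi[Y',\cdot]$ for some $Y'\in\fk$. It also vanishes on $\fk_{>k-2a}$, so (\ref{pair}) applied to $Y'$ gives $w(Y')\ge2a$. Then $Z$ is free of type (II), which is impossible.

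Thus $\fk\subset\fh_{k/2}$, and $\xi$ kills $[\fk,[\fk,\fk_{>0}]]$. The quotient $\fl/\fl_{>0}=\bar\fk_0$ is abelian, and the image of $\sigma$ in it is subpolynomial by admissibility. Let $\chi$ be the product of these quotient maps over a basis of $(\fk\cap\gamma_3\fh)^*$.
\end{proof}

\subsection{Averaging}

Let $\theta(x):\fg\to\fl$ be the derivative of $\sigma(x,\cdot)$ at the identity. It is a $1$-cochain whose coefficients are smooth along the orbits in $\Omega$, and $d\theta+\frac12[\theta,\theta]=0$. Put $a=\chi\theta$. Since $\E a=0$, we have $W:=\chi(\fl)=\chi(\fk)$.

Let $m_j(x)$ be a smooth average of $\chi\sigma(x,\cdot)$ at scale $2^j$, and let $m_{-1}=0$. Put $u_j=m_{j-1}-m_j$. For every $\epsilon>0$,
\begin{equation}\label{lp}
a=\sum_jdu_j,\qquad u_j=O(2^{\epsilon j}),\qquad du_j=O(2^{(\epsilon-1)j}),
\end{equation}
and the same bounds hold for all derivatives.

We first lift $a$, in the spirit of the Lyons--Victoir extension theorem \cite{LV}. Let $\mathfrak w=W\oplus\mathfrak w_2\oplus\mathfrak w_3$ be free nilpotent of step three, and let $g_n=e^{u_n}\cdots e^{u_0}$. By (\ref{lp}), $g_n^{-1}dg_n$ converges to a flat $\mathfrak w$-valued form $\vartheta$ with first layer $a$. Its second layer has mean
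\begin{equation}\label{drift}
-\tfrac12\sum_{i,j}\E[u_i,du_j].
\end{equation}
The series converges absolutely, because the derivative can be moved onto the factor with the larger index.

Form the fiber products $\tilde\fl=\fl\times_W\mathfrak w$ and $\tilde\fk=\fk\times_W\mathfrak w$. By Proposition \ref{almost}, triple brackets in $\fk$ depend only on images in $W$. So $\gamma_3\tilde\fk$ is the graph of a linear map defined on $\mathfrak w_3$. Put $\fl^*=\tilde\fl/\gamma_3\tilde\fk$. The kernel $\fk^*$ of $\fl^*\to\fg$ has step at most two. (In this subsection the stars do not denote duals.) The kernel of $\fl^*\to\mathfrak w/\mathfrak w_3$ is $\ker\chi\subset\fl$.

Write $(\theta,\vartheta)=\phi_0+\beta$ in $\fl^*$, where $\phi_0$ is the mean and $\beta$ takes values in $\fk^*$. The curvature $d\phi_0+\frac12[\phi_0,\phi_0]$ equals $-\frac12\E[\beta,\beta]$. Modulo $[\fk^*,\fk^*]$, the form $\beta$ is a cocycle with coefficients in the unipotent $\fg$-module $\fk^*/[\fk^*,\fk^*]$ tensored with $L^2_0(\Omega)$. We write $D$ for the differential.

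We now use the vanishing of reduced cohomology that underlies \cite{Sh,AY}. Take a central series $(\fg^i)$ of $\fg$ with $\fg^i=\fg^{i-1}+\mathbf RY_i$. Consider the vectors fixed by $\fg^{i-1}$ and orthogonal to those fixed by $\fg^i$. On them $Y_i$ is injective and commutes with $G$. Let $P_n$ be the sum over $i$ of the spectral projections where $1/n\le|Y_i|\le n$. Then $P_n\to1$ strongly on $L_0^2$. On each summand, $Y_i$ acts on cochains both invertibly and null-homotopically. Hence $P_n\beta=Dv_n$ for some $v_n$ in the range of $P_n$.

Put $\phi_n=\phi_0+\frac12\E[v_n,\beta]$. Its curvature is $\frac12\E[P_n\beta-\beta,\beta]$, which tends to zero. Its $W$-component is zero. The $W$-component of $v_n$ is $\sum_iP_nu_i$. So by (\ref{drift}) and dominated convergence, the $\mathfrak w_2$-component of $\phi_n$ also tends to zero.

The curvature and the $\mathfrak w_2$-component are affine functions on the finite-dimensional space $\phi_0+\operatorname{Hom}(\fg,[\fk^*,\fk^*])$. They therefore vanish together at some $\phi$. This $\phi$ is a homomorphism from $\fg$ to $\ker\chi\subset\fl$, and $q\phi$ induces the identity on $V$. So $q\phi$ is onto. Since $\dim\fg=\dim\fh$, it is an isomorphism. Its associated graded map is the blow-down chosen in Section 2.2. This proves Theorem \ref{main}. \qed

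\section{Consequences}

Let $\Gamma$ and $\Gamma'$ be finitely generated torsion-free nilpotent groups. Let $G$ and $H$ be their real Mal'cev completions, and assume that one of these satisfies $(*)$.

\subsection{BiLipschitz classification}

\begin{co}
The groups $\Gamma$ and $\Gamma'$ are biLipschitz equivalent if and only if there is an isomorphism $\Phi:G\to H$ such that $\Phi(\Gamma)$ and $\Gamma'$ have the same covolume.
\end{co}

\begin{proof}
Normalize the Haar measures so that both lattices have covolume one. Their rescaled counting measures converge to the corresponding Haar measures of $G_\infty$ and $H_\infty$. So every blow-down of a biLipschitz bijection preserves measure. An isomorphism has the same determinant as its associated graded map, and Theorem \ref{main} gives $\Phi$.

Conversely, two lattices of equal covolume have bounded fundamental domains of equal measure. Hall's marriage theorem matches the two tilings so that matched tiles meet. The resulting bijection moves points a bounded distance, and so it is biLipschitz.
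\end{proof}

Since $\operatorname{Aut}(G)$ has finitely many components, there is a dichotomy. If some derivation of $\fg$ has nonzero trace, all lattices in $G$ are biLipschitz equivalent. Otherwise the covolume is a complete invariant of them.

\subsection{The least distortion}

Fix finite symmetric generating sets. Norm the abelianizations of $G$ and $H$ so that the unit balls are the convex hulls of the generators.

\begin{co}
If $\Gamma$ and $\Gamma'$ are quasi-isometric, the infimum of the multiplicative constants of quasi-isometries between their word metrics is
\[
\inf_\Phi\ \max\big(\|\Phi_{\rm ab}\|,\|\Phi_{\rm ab}^{-1}\|\big),
\]
where $\Phi$ runs over the isomorphisms $G\to H$.
\end{co}

\begin{proof}
By \cite{P1}, the word metrics are asymptotic to the Carnot--Carath\'eodory metrics of these norms. The displayed maximum $A$ is the biLipschitz constant of the associated graded map of $\Phi$. So $\Phi$ gives quasi-isometries with any multiplicative constant larger than $A$. Conversely, blow-downs inherit the multiplicative constant of a quasi-isometry, and Theorem \ref{main} applies.
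\end{proof}

\subsection{The hypothesis}

\begin{prop}
If $\fh$ fails $(*)$, then its center has dimension at least two, it needs at least five generators, it has dimension at least eight, and it is not Carnot.
\end{prop}

\begin{proof}
The central subspace $[\fz_2,\fz_2]$ must have dimension at least two. Since $[\fz_2,\gamma_2\fh]=0$, we get $\dim\pi\fz_2\ge3$. A triple bracket with an entry in $\fz_2$ vanishes, while $\gamma_3\fh\ne0$. So there are at least two further generators. Also $\gamma_2\fh$ is not central, so its dimension is at least three. Finally, in a Carnot algebra $[\fz_2,\fz_2]$ lies in the second layer.
\end{proof}

An eight-dimensional algebra that fails $(*)$ is given by
\[
[X,Y]=W,\qquad[X,W]=[P,Q]=T,\qquad[P,Q']=Z.
\]
We used $(*)$ only to ensure that $[\fh,I]\subset\gamma_3\fh$ in Lemma \ref{hofer}. Without it, the symplectic maps in that lemma are replaced by contact maps of a general group of step two, and our argument does not apply.

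\end{document}
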